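\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\pee}{\mathbb P}
\newcommand{\la}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{\bf Rigidity and isomorphism under\\ finitary coding in the low-temperature\\ Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the low-temperature plus-phases of the Ising model on $\Z^d$, $d\geq2$, and their contour fields, under finitary coding. No plus-phase below the critical temperature is a finitary factor of the plus-phase at another such temperature, even if the code may use unlimited independent noise. The contour field, on the contrary, is finitarily isomorphic to an i.i.d.\ field at every temperature. So are random-cluster measures and Potts contour fields, whenever the free and wired measures coincide. As a by-product we obtain a finitary substitute for Ornstein's factor theorem. Boundary effects are controlled throughout by comparing two copies of the system on the set where they disagree.
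\end{abstract}

\section{Introduction}

A code is finitary if each output symbol can be read from a finite, though random, window of the input. For mixing finite-state Markov chains, such codes are governed by entropy. Chains of equal entropy are finitarily isomorphic \cite{KS1,KS2}, and a chain codes onto any chain of smaller entropy \cite{AJR}. In higher dimensions, del Junco \cite{dJ} constructed finitary codes from Markov fields onto i.i.d.\ fields. In the opposite direction phase transitions intervene: van den Berg and Steif \cite{BS} proved that the Ising plus-phase is a finitary factor of an i.i.d.\ field exactly when the Gibbs measure is unique. See \cite{Sp,HS} for other models.

This leaves two questions at low temperature. The first is how the plus-phases are related to each other. Do they form one further class, within which entropy decides? The second concerns the contour field, that is, the configuration up to a global flip. Ray and Spinka \cite{RS} showed that it is a finitary factor of an i.i.d.\ field, and Harel and Spinka \cite{HS} did the same for the random-cluster model. Is it finitarily \emph{isomorphic} to one? This would follow from the finitary version of Ornstein's factor theorem, conjectured in \cite{Ru,Sm}, but Gabor \cite{Ga} disproved that conjecture. The best general result we know, due to Meyerovitch and Spinka \cite{MS}, gives an isomorphism after adjoining a correlated field of small entropy. To our knowledge both questions were open.

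Here we answer both, in every dimension $d\geq2$ and at every temperature below the critical one. The plus-phases are as rigid as they can be: no finitary code leads from one of them to another. The contour fields are all finitarily isomorphic to i.i.d.\ fields. The second statement rests on a general theorem about direct factors, which also applies to the random-cluster model, where there is no finite-range Markov property.

Our low-temperature setting comes from the work of Chazottes and Redig \cite{CR} on occurrences of patterns. They faced the failure of uniform mixing in the plus-phase, and got around it by following the disagreements between two copies, in the manner of \cite{BM}. They then treated cubes separated by corridors one at a time, and singled out patterns which cannot overlap themselves. Some of our steps use similar devices, to obtain exact codes in place of approximate laws.

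Section \ref{setup} contains the definitions and the known facts we rely on. The theorems are stated in Section \ref{results} and proved in Section \ref{proofs}.

\section{Notations, definitions}\label{setup}

\subsection{Configurations, Ising, Potts and random-cluster measures}

Let $d\geq2$ and $\la_n=[-n,n]^d\cap\Z^d$. We write $\theta_x$ for the shifts and $e_1,\dots,e_d$ for the unit vectors. In a finite volume $\la$, the Ising measure with plus boundary condition gives weight $\exp(\beta\sum\si_x\si_y)$ to a configuration equal to $+1$ outside $\la$. The sum runs over the nearest-neighbor edges meeting $\la$. The limit $\la\uparrow\Z^d$ is the plus-phase $\mu^+_\beta$, and its image under the global flip is $\mu^-_\beta$. Both are ergodic. The magnetization $m(\beta)=\mu^+_\beta(\si_0)$ is non-decreasing, and positive for $\beta>\beta_c$. See \cite{FV} for these facts and for the Griffiths and FKG inequalities.

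Put $M_n=|\la_n|^{-1}\sum_{x\in\la_n}\si_x$ and $a_n=|\la_n|/n$, so that
\[
2(2n+1)^{d-1}\leq a_n\leq3(2n+1)^{d-1}.
\]
For $\beta>\beta_c$ and $0<\delta<1$ define
\begin{equation}\label{defW}
w_\beta(\delta)=\liminf_{n\to\infty}-\frac1{a_n}\log\mu^+_\beta\big(M_n\leq-(1-\delta)m(\beta)\big),
\qquad W(\beta)=\lim_{\delta\downarrow0}w_\beta(\delta).
\end{equation}
The limit is monotone. In words, $W(\beta)$ is the cost, per unit of surface, of filling a cube with the wrong phase.

The Potts model has colors in $\Z/q\Z$ and a factor $e^{2\beta}$ for each edge whose ends have the same color. Its ordered phase is the limit with boundary color $0$; for $q=2$ this is $\mu^+_\beta$. Its \emph{contour field} is
\[
G_x=(\si_{x+e_i}-\si_x \bmod q)_{1\leq i\leq d}.
\]

For $0<p<1$ and real $q\geq1$, let $\phi^0_\la$ and $\phi^1_\la$ be the free and wired random-cluster measures in a box, and $\phi^0$, $\phi^1$ their limits. An edge $\{x,x+e_i\}$ is recorded at the site $x$. We use the following facts from \cite{Gr}.
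\begin{itemize}
\item Given the other edges, an edge is open with probability $p$ if its ends are connected without it, and with probability $p'=p/(p+q(1-p))$ otherwise.
\item On the edges of $\la$, both limits lie stochastically between $\phi^0_\la$ and $\phi^1_\la$. They coincide for all but countably many $p$.
\item There is almost surely at most one infinite cluster.
\item Let $q\geq2$ be an integer, $p=1-e^{-2\beta}$, and let $\omega$ have law $\phi^1$. Color the infinite cluster $0$ and the finite clusters independently and uniformly. The result $\si$ is the ordered Potts phase. Given $\si$, the edges with equal colors at their ends are open independently with probability $p$, and the others are closed.
\end{itemize}

\subsection{Patterns, noise, finitary codes}

A \emph{field} is a stationary random field on $\Z^d$ whose value at a site is a finite or countable list of symbols, each from a finite alphabet. These symbols are its \emph{coordinates}, and we use the product topology. A \emph{pattern} assigns values to finitely many coordinates. The entropy of a finite-valued field is $h(\cdot)$, and $H(\eps)$ is the entropy of a coin with bias $\eps$.

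A \emph{noise} is an i.i.d.\ field whose values are infinite sequences of fair bits. We identify such a sequence with a uniform point of $[0,1)$. Finitely or countably many independent noises form a noise, by interleaving. In a pair such as $(X,N)$, the noise $N$ is always independent of $X$.

A field $Y$ is a \emph{finitary factor} of $X$ if $Y=\Phi(X)$, where $\Phi$ commutes with shifts and its restriction to a set of full measure is continuous. It is a \emph{local factor} if $Y_0$ depends on a fixed finite set of coordinates. If $\Phi$ has a finitary inverse, it is a \emph{finitary isomorphism}, and we write $X\cong Y$. A field is \emph{finitarily Bernoulli} if it is finitarily isomorphic to a finite-valued i.i.d.\ field.

A finite-valued variable is \emph{decided by $X$ up to $\eps$} if there is a finite set of coordinates of $X$ with the following property. With probability at least $1-\eps$, the pattern observed on this set determines the variable almost surely. Errors add when such statements are chained. For jointly stationary $X$ and $Y$, the field $Y$ is a finitary factor of $X$ if and only if each coordinate of $Y$ is decided by $X$ up to every $\eps>0$.

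\begin{definition}
A field $(E,b)$, with $b$ finite-valued, is an \emph{independent extension} of $E$ if, given $E$, the variables $b_x$ are independent and the law of $b_0$ depends on a fixed finite set of coordinates of $E$. It is \emph{non-trivial} if, with positive probability, this law is not a point mass.
\end{definition}

We use Rokhlin's lemma for free $\Z^d$-actions \cite{KW}. We also use McMillan's theorem \cite{Ki}: for an ergodic finite-valued field $X$ and growing cubes $C$, minus the logarithm of the probability of the observed pattern $X_C$, divided by $|C|$, tends to $h(X)$ in probability.

\subsection{Disagreement at low temperatures}

For $\beta>\beta_c$ the boundary condition is never forgotten. Passing to contours does not remove the problem: for $d\geq3$ and large $\beta$, a boundary condition can force an interface through the origin \cite{Do}. So we cannot rely on mixing which is uniform over spin boundary conditions. What survives is the following theorem of Bodineau \cite{Bo} and Raoufi \cite{Ra}, valid for all $\beta$ and $p$:
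\begin{equation}\label{BR}
\begin{gathered}
\text{every stationary Ising Gibbs measure is }\alpha\mu^+_\beta+(1-\alpha)\mu^-_\beta
\text{ for some }\alpha\in[0,1],\\
\text{and }\phi^0=\phi^1\text{ for }q=2 .
\end{gathered}
\end{equation}

We also need an inequality of Lebowitz \cite{Le}, whose short proof we recall. In a finite volume with plus boundary condition, let $\langle\cdot\rangle_\pm$ be the Ising measures with the extra weight $\exp(\pm\sum s_x\si_x)$, where $s_x\geq0$. Put $u_x=\langle\si_x\rangle_+$ and $v_x=\langle\si_x\rangle_-$. Then for all $x,y\in\Z^d$,
\begin{equation}\label{leb}
\langle\si_x\si_y\rangle_+-\langle\si_x\si_y\rangle_-\geq|u_xv_y-u_yv_x| .
\end{equation}
Indeed, take independent samples $\si$ and $\tilde\si$ of $\langle\cdot\rangle_+$ and $\langle\cdot\rangle_-$. Condition on their disagreement set, that is, on $t=\si\tilde\si$. Then $\si$ is a ferromagnet with couplings $\beta(1+t_xt_y)\geq0$ and fields $s_x(1-t_x)\geq0$. By Griffiths' inequality, $\E[\si_x\si_y(1-t_x)(1+t_y)]\geq0$. Expanding this, and exchanging $x$ and $y$, gives \eqref{leb}.

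\section{Results}\label{results}

\subsection{Rigidity of the plus-phase}

\begin{theorem}[Rigidity]\label{rigid}
Let $\beta,\beta'>\beta_c$. Let $\si$ have law $\mu^+_\beta$ and let $V$ be an independent noise. If some finitary factor of $(\si,V)$ has law $\mu^+_{\beta'}$, then $\beta'=\beta$.
\end{theorem}

Thus a plus-phase can be neither heated nor cooled to another one by a finitary rule. Entropy plays no role, since the noise supplies an infinite amount of it. The proof shows that $W$ is preserved by such a factor map, and that $W$ is strictly increasing.

\begin{remark}
Fix $h\geq\log2$. For each $\beta>\beta_c$, pair $\mu^+_\beta$ with an independent finite-valued i.i.d.\ field so that the total entropy is $h$. This gives a continuum of nearest-neighbor Markov fields of equal entropy, none of which is a finitary factor of another. They are all measurably isomorphic to the same i.i.d.\ field. This follows, for instance, from Theorem \ref{contours} below, because the contours and the positivity of the magnetization determine the spins.
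\end{remark}

\subsection{Isomorphism of contours and clusters}

\begin{theorem}[Contours]\label{contours}
The contour field of $\mu^+_\beta$ is finitarily Bernoulli for every $\beta>0$. More generally, so is the contour field of the ordered $q$-state Potts phase, whenever $\phi^0=\phi^1$ at $p=1-e^{-2\beta}$.
\end{theorem}

\begin{theorem}[Clusters]\label{clusters}
Let $0<p<1$ and $q\geq1$. If $\phi^0=\phi^1$, then this measure is finitarily Bernoulli.
\end{theorem}

Finite-valued i.i.d.\ fields of equal entropy are finitarily isomorphic \cite{KS1,Se}. Hence entropy is a complete finitary invariant for all the fields in these two theorems.

\subsection{Direct factors}

\begin{theorem}[Direct factors]\label{direct}
Let $E$ be a non-constant finite-valued field. Suppose that there is a field $Z$, independent of $E$, such that $(E,Z)$ is finitarily isomorphic to a noise. Then every non-trivial independent extension of $E$ is finitarily Bernoulli.
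\end{theorem}

\begin{remark}
In particular, $E$ becomes finitarily Bernoulli when it is paired with an \emph{independent} i.i.d.\ field of arbitrarily small positive entropy. We do not know whether $E$ itself must be finitarily Bernoulli. Nor do we decide whether every Markov field which is a finitary factor of an i.i.d.\ field is finitarily Bernoulli. Our constructions give no bounds on the coding windows.
\end{remark}

\section{Proofs}\label{proofs}

In Subsections \ref{rare}--\ref{rigidproof} we fix $\beta,\beta'>\beta_c$ and write $m=m(\beta)$, $m'=m(\beta')$. The average spin of $\si'$ in $\la_n$ is $M'_n$.

\subsection{Conditioning on rare events}\label{rare}

A stationary law of a triple $(\si,V,\si')$ has \emph{type} $(\alpha,\alpha')$ if $\si$ has law $\alpha\mu^+_\beta+(1-\alpha)\mu^-_\beta$, $V$ is a noise independent of $\si$, and $\si'$ has law $\alpha'\mu^+_{\beta'}+(1-\alpha')\mu^-_{\beta'}$.

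\begin{lemma}\label{cond}
Let $\lambda$ have a type, and let $A_n$ be events with $\log\lambda(A_n)=o(|\la_n|)$ along a subsequence. Let $\bar\lambda$ be a limit point, along this subsequence, of
\[
\frac1{|\la_n|}\sum_{x\in\la_n}\theta_x\lambda(\,\cdot\mid A_n).
\]
Then $\bar\lambda$ has a type, and its support is contained in that of $\lambda$.
\end{lemma}

\begin{proof}
The law $\bar\lambda$ is stationary, and the claim about supports is clear. Let $\Delta$ be a cube and $f$ a function of finitely many coordinates of $(\si,V)$. Let $\gamma_\Delta f$ be obtained by resampling $\si$ in $\Delta$ from the Ising specification, and $V$ in $\Delta$ independently. The function $g=f-\gamma_\Delta f$ is bounded and local.

Let $x$ run through the points in $\la_n$ of one coset of a sufficiently sparse sublattice. Condition on $(\si,V)$ outside the cubes $x+\Delta$. The variables $g\circ\theta_x$ are then independent and centered. By Hoeffding's inequality, applied to each of the finitely many cosets,
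\[
\lambda\Big(\Big|\sum_{x\in\la_n}g\circ\theta_x\Big|>\eps|\la_n|\Big)\leq Ce^{-c|\la_n|},
\]
with $c=c(\eps,g)>0$. This probability is negligible compared with $\lambda(A_n)$, so $\bar\lambda(g)=0$. As $f$ and $\Delta$ are arbitrary, under $\bar\lambda$ the field $\si$ is Gibbs and $V$ is an independent noise. The same argument shows that $\si'$ is Gibbs. Now apply \eqref{BR}.
\end{proof}

Any law with a type satisfies $|\bar\lambda(\si_0)|\leq m$. Applying the lemma to the events $\{\pm M_n>m+\eps\}$, we find that for each $\eps>0$ there is $c>0$ such that, for large $n$,
\begin{equation}\label{upper}
\mu^+_\beta(|M_n|>m+\eps)\leq e^{-c|\la_n|}.
\end{equation}
On the other hand, flipping all spins in $\la_n$ affects only the $2d(2n+1)^{d-1}$ boundary edges. It therefore changes a weight by a factor at most $e^{2d\beta a_n}$. With the ergodic theorem, this gives for each $\delta$ and large $n$
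\begin{equation}\label{lower}
p_n(\delta):=\mu^+_\beta\big(M_n\leq-(1-\delta)m\big)\geq\tfrac12e^{-2d\beta a_n}.
\end{equation}
In particular $W(\beta)$ is finite.

\subsection{Strict monotonicity of the cost}

The summation of \eqref{leb} along lines in the next proof is the argument used by Lebowitz and Pfister \cite{LP} for the surface tension.

\begin{lemma}\label{mono}
If $\beta_c<\beta_1<\beta_2$, then $W(\beta_2)\geq W(\beta_1)+m(\beta_1)^3(\beta_2-\beta_1)/6$.
\end{lemma}

\begin{proof}
For $s>0$ put
\[
K_n(\beta,s)=\frac1{a_n}\log\frac{\mu^+_\beta(e^{sa_nM_n})}{\mu^+_\beta(e^{-sa_nM_n})},
\qquad k(\beta,s)=\liminf_{n\to\infty}K_n(\beta,s).
\]
Jensen's inequality and \eqref{upper} give, for $\eps>0$ and large $n$,
\begin{gather*}
e^{sa_nm}\leq\mu^+_\beta(e^{sa_nM_n})\leq2e^{sa_n(m+\eps)},\\
p_n(\delta)e^{sa_n(1-\delta)m}\leq\mu^+_\beta(e^{-sa_nM_n})\leq p_n(\delta)e^{sa_n(m+\eps)}+2e^{sa_n(1-\delta)m}.
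\end{gather*}
Hence
\[
\min\{w_\beta(\delta),s\delta m\}\leq k(\beta,s)\leq w_\beta(\delta)+s\delta m .
\]
Letting $\delta\downarrow0$ on the right gives $k(\beta,s)\leq W(\beta)$. Together with the left inequality, this shows that $k(\beta,s)\to W(\beta)$ as $s\to\infty$.

Now take $\beta\in[\beta_1,\beta_2]$ and $s\geq4d\beta_2/m(\beta_1)$. Work in $\la_L$, $L>n$, with plus boundary condition. Let $\psi(s)$ be the logarithm of the partition function with the extra weight $e^{sa_nM_n}$. Let $\langle\cdot\rangle_\pm$, $u$, $v$ correspond to $\pm s$, as in \eqref{leb}. We have $m\leq u_x\leq1$ and $v_x\leq u_x$. Put $\rho_x=v_x/u_x$, which equals $1$ outside $\la_L$. By \eqref{leb},
\[
\frac{\partial}{\partial\beta}\big(\psi(s)-\psi(-s)\big)
=\sum_{\{x,y\}}\big(\langle\si_x\si_y\rangle_+-\langle\si_x\si_y\rangle_-\big)
\geq m^2\sum_{\{x,y\}}|\rho_x-\rho_y| .
\]
Consider a line parallel to $e_1$ which meets $\la_n$. Its edges contribute to the last sum at least $1-\rho_x\geq u_x-v_x$, for every $x$ on the line. Average over its points $x\in\la_n$ and sum over lines. The derivative is then at least
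\[
\tfrac13m^2a_n\big(\langle M_n\rangle_+-\langle M_n\rangle_-\big).
\]
Here $\langle M_n\rangle_+\geq m$. Flipping $\la_n$ shows that $\psi(-s)\geq\psi(s)-2d\beta a_n$, and $\psi(s)\geq\psi(0)$. By convexity of $\psi$,
\[
a_n\langle M_n\rangle_-=\psi'(-s)\leq\frac{\psi(0)-\psi(-s)}s\leq\frac{2d\beta a_n}s\leq\frac{ma_n}2 .
\]
So the derivative is at least $m(\beta_1)^3a_n/6$. Integrate over $\beta$ and let $L\to\infty$ to obtain
\[
K_n(\beta_2,s)\geq K_n(\beta_1,s)+m(\beta_1)^3(\beta_2-\beta_1)/6 .
\]
Finally let $n\to\infty$ and then $s\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{rigid}}\label{rigidproof}

That finitary codes transport large deviation bounds is the idea of Marton and Shields \cite{MaSh} and of \cite{BS}. This gives one inequality between $W(\beta)$ and $W(\beta')$. To get the other, we show that the code also constrains the two minus-phases.

Suppose that $\si'=\Phi(\si,V)$ with $\Phi$ finitary. Let $\lambda^+$ be the law of $(\si,V,\si')$, which has type $(1,1)$, and let $\mathcal S$ be its support.

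\emph{Step 1: a law of type $(\alpha,\alpha')$ carried by $\mathcal S$ has $\alpha'\geq\alpha$.}
If a pattern of $(\si,V)$ determines $\si'_x$ under $\lambda^+$, then it does so at every point of $\mathcal S$, because the exceptional set is open and $\lambda^+$-null. Hence, for $\lambda^+$-almost every $(\si,V)$, the only $\si'$ with $(\si,V,\si')\in\mathcal S$ is $\Phi(\si,V)$.

Under the given law, the event $\{M_n\to m\}$ has probability $\alpha$. Conditioned on it, $(\si,V)$ has the same law as under $\lambda^+$. So on this event $\si'=\Phi(\si,V)$ and $M'_n\to m'$ almost surely. The latter event has probability $\alpha'$.

\emph{Step 2.} Let $\lambda$ be a law with a type, carried by $\mathcal S$, and let $\delta>0$. Then there is $c>0$ such that, for large $n$,
\begin{equation}\label{compare}
\lambda\big(M_n/m\geq M'_n/m'+\delta\big)\leq e^{-c|\la_n|}.
\end{equation}
Otherwise Lemma \ref{cond} applies to these events. It produces a law on $\mathcal S$ whose type satisfies $2\alpha-1\geq2\alpha'-1+\delta$, contrary to Step 1.

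\emph{Step 3: $W(\beta')\geq W(\beta)$.}
Let $p'_n(\delta)$ be defined as in \eqref{lower}, at $\beta'$, and let $\delta<1/2$. By \eqref{compare} for $\lambda^+$,
\[
p'_n(\delta)\leq p_n(2\delta)+e^{-c|\la_n|}.
\]
The last term is negligible by \eqref{lower}. So $w_{\beta'}(\delta)\geq w_\beta(2\delta)$, and we let $\delta\downarrow0$.

\emph{Step 4: $W(\beta')\leq W(\beta)$.}
Choose $\delta_n\downarrow0$ so slowly that $p'_n(\delta_n)\geq\frac12e^{-2d\beta'a_n}$ for large $n$. Apply Lemma \ref{cond} to $\lambda^+$ and the events $\{M'_n\leq-(1-\delta_n)m'\}$. The limit $\lambda^-$ is carried by $\mathcal S$ and has $\alpha'=0$. By Step 1 it has type $(0,0)$. Now \eqref{compare} for $\lambda^-$ gives
\[
\mu^-_\beta\big(M_n\geq(1-\delta)m\big)\leq\mu^-_{\beta'}\big(M'_n\geq(1-2\delta)m'\big)+e^{-c|\la_n|}.
\]
After a global flip, this reads $p_n(\delta)\leq p'_n(2\delta)+e^{-c|\la_n|}$. We conclude as in Step 3.

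Thus $W(\beta)=W(\beta')$, and $\beta=\beta'$ by Lemma \ref{mono}. \qed

\subsection{Split factors and towers}

We say that a finitary factor map $\Theta\to E$ \emph{splits} if there is a finitary isomorphism $(\Theta,N)\cong(E,N')$, with noises $N$ and $N'$, whose first component is the given map. A composition of split maps splits, and discarding an independent noise is a split map.

A field $X$ is \emph{stable} if $(X,N)$ is finitarily isomorphic to a noise. A stable field is a factor of an i.i.d.\ field, hence mixing. If $\Theta\to E$ splits, then $\Theta$ is stable if and only if $E$ is.

\begin{lemma}\label{adjoin}
If $(E,b)$ is an independent extension of $E$, then $(E,b)\to E$ splits.
\end{lemma}

\begin{proof}
At each site $x$, cut $[0,1)$ into consecutive intervals $I_a$ of lengths $\pee(b_x=a\mid E)$. Let $N'_x$ be the point of $I_{b_x}$ with relative position $N_x$. Given $E$, the $N'_x$ are independent and uniform. The map and its inverse are continuous off a null set.
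\end{proof}

In particular, a noise is finitarily isomorphic to a noise paired with any finite-valued i.i.d.\ field.

A non-constant mixing field $P$ is almost surely not periodic. Indeed, if $\theta_tP=P$ with positive probability for some $t\neq0$, then by ergodicity $P_0=P_{kt}$ almost surely for all $k$, which contradicts mixing. In particular the law of $P$ has no atoms.

\begin{lemma}\label{tower}
Let $P$ be finite-valued, non-constant and mixing. For every cube $C$ and $\eta>0$ there is a random set $\Gamma$, a local factor of $P$, such that the cubes $x+C$, $x\in\Gamma$, are disjoint and cover the origin with probability at least $1-\eta$.
\end{lemma}

\begin{proof}
Take a Rokhlin tower of shape $C$ which covers all but $\eta/2$. Approximate its base by a local event, and delete all occurrences of this event whose cube meets the cube of another occurrence. If the approximation is close enough, the remaining occurrences form a suitable $\Gamma$.
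\end{proof}

\subsection{Writing lemma and proof of Theorem \ref{direct}}

A \emph{link} between $P$ and $Q$ is a field $\Theta$ together with split factor maps $\Theta\to P$ and $\Theta\to Q$. It induces a joint law of $(P,Q)$. The next lemma writes the information on $Q$ which $P$ lacks into fresh symbols $b$. These play the role of the fillers of \cite{KS1}.

\begin{lemma}\label{write}
Let $P$ and $Q$ be linked finite-valued fields, with $P$ non-constant and mixing. Let $(P,b)$ be an independent extension of $P$ such that $h(P,Q)<h(P,b)$. For every $\eps>0$ there is a link between $(P,b)$ and $Q$ which induces the same joint law of $(P,Q)$, and in which $Q_0$ is decided by $(P,b)$ up to $\eps$.
\end{lemma}

\begin{proof}
After adding a noise to $\Theta$, we may take $\Theta=(P,V)$ with $V$ a noise. Choose $\eta<\min(\eps,1)/4$ such that $h(P,Q)+H(\eta)<h(P,b)$.

Let $V^{\ell}$ consist of the first $\ell$ bits of $V$ at each site. Choose $\ell$ so large that the pattern of $(P,V^\ell)$ on $\la_\ell$ determines $Q_0$ with probability at least $1-\eta$, and that the conditional law of $b_0$ depends only on $P_{\la_\ell}$. Put $\zeta_x=Q_x$ if the pattern on $x+\la_\ell$ determines $Q_x$, and $\zeta_x={?}$ otherwise. Then $h(P,\zeta)\leq h(P,Q)+H(\eta)$, so we can fix $a,a'$ with
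\[
h(P,\zeta)-h(P)<a<a'<h(P,b)-h(P).
\]

\emph{One cube.} Let $C$ be a cube, $C^\circ=\{x:x+\la_\ell\subseteq C\}$ and $\kappa=P_C$. The conditional laws of $\zeta_{C^\circ}$ and of $b_{C^\circ}$ given $P$ depend only on $\kappa$. Given $\kappa$, call a value of $\zeta_{C^\circ}$ \emph{light} if its probability is less than $e^{-a|C|}$. Call a value of $b_{C^\circ}$ \emph{large} if its probability exceeds $e^{-a'|C|}$. Apply McMillan's theorem to $P$, $(P,\zeta)$ and $(P,b)$, on $C$ and on $C^\circ$. It shows that both kinds of value occur with probability tending to $0$ as $C$ grows.

For each $\kappa$, represent the values of $\zeta_{C^\circ}$ by consecutive subintervals of $[0,1)$, with lengths equal to their probabilities and with the light values last. Represent the values of $b_{C^\circ}$ by consecutive subintervals as well. Couple the two variables through one uniform point. Call a value of $b_{C^\circ}$ \emph{clear} if its interval lies inside a single interval of the first family. A clear value, together with $\kappa$, determines $\zeta_{C^\circ}$.

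The interval of a value which is not clear either lies in the union of the light intervals, or contains in its interior the right endpoint of an interval which is not light. There are at most $e^{a|C|}$ such endpoints. So the conditional probability $f(\kappa)$ of a value which is not clear satisfies
\[
f(\kappa)\leq\pee(\text{light}\mid\kappa)+\pee(\text{large}\mid\kappa)+e^{(a-a')|C|}.
\]
Fix $C$ such that $\E f(P_C)\leq\eta$ and $|C^\circ|\geq(1-\eta)|C|$.

\emph{Many cubes.} Take $\Gamma$ from Lemma \ref{tower}. The events $\{0\in\Gamma+t\}$, $t\in C$, are disjoint. So, after replacing $\Gamma$ by one of these translates,
\begin{equation}\label{shift}
|C|\;\E\big[\mathbf 1_{\{0\in\Gamma\}}f(P_C)\big]\leq\eta .
\end{equation}
Given $(P,V)$, sample $b$ as follows, all choices being independent. For $x\in\Gamma$, sample $b_{x+C^\circ}$ from the above coupling, conditionally on $P_{x+C}$ and $\zeta_{x+C^\circ}$. At the remaining sites, sample $b$ from its conditional law given $P$. The restrictions of $V$ to disjoint cubes are independent, so $(P,b)$ has the prescribed law.

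Let $\Theta'=(P,V,b)$, and regard a block on a cube of the tower as one symbol placed at the corresponding point of $\Gamma$. Then $\Theta'$ is an independent extension of $(P,V)$. By Lemma \ref{adjoin}, the map $\Theta'\to\Theta\to Q$ splits.

In the other direction, condition on $(P,b)$. The blocks of $V^\ell$ on the cubes and its values at the other sites are independent, with locally determined laws. The remaining bits of $V$ form an independent noise. So $\Theta'\to(P,b)$ splits too. Hence $\Theta'$ is a link, and the law of $(P,Q)$ has not changed.

Finally, $Q_0$ can be read from a fixed window of $(P,b)$ unless one of three events occurs. The origin may lie in no inner cube $x+C^\circ$, which has probability at most $2\eta$. The value of $b$ on that cube may fail to be clear, which has probability at most $\eta$ by \eqref{shift}. Or this value may give $\zeta_0={?}$, which has probability at most $\eta$.
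\end{proof}

\begin{proof}[Proof of Theorem \ref{direct}]
We first show that $E$ is stable, by Eilenberg's swindle. A noise is isomorphic to countably many independent noises, and hence to a sequence of independent copies of $(E,Z)$. Adding one more copy of $E$ to this sequence, and relabeling, leaves its law unchanged. Thus $(E,N)$ is finitarily isomorphic to a noise.

Let $X=(E,b)$ be a non-trivial independent extension, and let $h=h(X)>h(E)$. Choose independent non-constant finite-valued i.i.d.\ fields $F$ and $c$ with $h(E)+h(F)<h$, such that $Y=(F,c)$ has entropy $h$.

Pick a configuration in the support of $E$ for which the conditional law of $b_0$ is not a point mass. For $k\geq1$, let $\Gamma_k$ be the set of occurrences in $E$ of the restriction of this configuration to $\la_{k+r}$, where $r$ is the range of the conditional law. Put $\Gamma_0=\Z^d$. These sets decrease, and their densities are positive and tend to $0$. Let $P^k$ be $X$ with the symbols $b_x$, $x\in\Gamma_k$, erased. Then $P^0=E$, and $P^l$ is an independent extension of $P^k$ for $l>k$. All the $P^k$ are stable. By conditional independence,
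\[
h(P^k)<h\qquad\text{and}\qquad h(P^k)\uparrow h .
\]
Define $Q^k$ from $Y=(F,c)$ in the same way.

Take $E$ and $F$ independent. Then $(E,F)\to E$ splits by Lemma \ref{adjoin}, and $(E,F)\to F$ splits because $E$ is stable. So $P^0$ and $Q^0$ are linked, and $h(P^0,Q^0)<h$.

Suppose that $P^i$ and $Q^j$ are linked and that $h(P^i,Q^j)<h$. Choose $i'>i$ with $h(P^{i'})>h(P^i,Q^j)$. Lemma \ref{write} gives a link between $P^{i'}$ and $Q^j$ which extends the joint law of $(P^i,Q^j)$, and in which $Q^j_0$ is decided by $P^{i'}$ up to $\eps$. If $S$ is the alphabet of $Q^j$, Fano's inequality gives
\[
h(P^{i'},Q^j)\leq h(P^{i'})+H(\eps)+\eps\log|S|<h
\]
for small $\eps$. We can therefore repeat the step with the two sides exchanged, and continue alternately, with $\eps\to0$.

The successive joint laws are consistent, so they define a stationary joint law of $(X,Y)$. Under it, $Y_0$ is decided by $Q^j_0$ up to an error which tends to $0$ as $j\to\infty$. Moreover $Q^j_0$ is decided up to $\eps$ by the local factor $P^{i'}$ of $X$. Hence $Y$ is a finitary factor of $X$. By symmetry $X$ is a finitary factor of $Y$, and so $X\cong Y$.
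\end{proof}

\subsection{Reversible coupling from the past}

The next lemma is a form of coupling from the past \cite{PW}. The time-reversed dynamics is kept as well, as in Fill's algorithm \cite{Fi}.

\begin{lemma}\label{cftp}
Let $(E,X)$ be a field with $X$ finite-valued; $E$ may be constant. Suppose that for each $\eps>0$ there is a law-preserving finitary isomorphism
\[
T:(E,X,N)\mapsto(E,X',N')
\]
such that $X'_0$ is decided by $(E,N)$ up to $\eps$. Then $(E,X)\to E$ splits.
\end{lemma}

\begin{proof}
Start from $(E,X^0)=(E,X)$ and independent noises $R^1,R^2,\dots$. For maps $T_k$ to be chosen below, define
\[
(E,X^k,N^k)=T_k^{-1}(E,X^{k-1},R^k).
\]
By induction, $(E,X^k)$ has the law of $(E,X)$, and $N^1,\dots,N^k$ are independent noises, independent of it. Thus $(E,X,(R^k))\mapsto(E,(N^k))$ is a finitary map onto $E$ paired with a noise.

Suppose that $T_1,\dots,T_k$ have been chosen. The fields $X^0,\dots,X^k$ are finitary factors of $(E,X^k,N^1,\dots,N^k)$. So there is a finite set $\la$ such that $(X^0_0,\dots,X^k_0)$ is decided up to $1/k$ by $E$, $N^1,\dots,N^k$ and $X^k_\la$. Choose $T_{k+1}$ with $\eps=1/(k|\la|)$. The same vector is then decided up to $2/k$ by $(E,N^1,\dots,N^{k+1})$.

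It follows that every $X^j$ is a finitary factor of $(E,(N^k))$. So is every $R^j$, being a component of $T_j(E,X^j,N^j)$. Hence our map has a finitary inverse.
\end{proof}

\subsection{Proof of Theorem \ref{clusters}}

Let $\omega$ have law $\phi=\phi^0=\phi^1$. We may assume that $q>1$, so that $p'<p$.

\begin{lemma}\label{fk}
The field $\omega$ is stable.
\end{lemma}

\begin{proof}
We follow the disagreement between a free and a wired copy of the heat-bath dynamics, as in \cite{HS}, but we make the dynamics invertible.

For $0<r<1$ put $I_1=[0,r)$ and $I_0=[r,1)$. For $(a,u)\in\{0,1\}\times[0,1)$ define $J_r(a,u)=(a',u')$ as follows: $a'$ is given by $u\in I_{a'}$, and $u'$ has the same relative position in $I_a$ as $u$ has in $I_{a'}$. This is an involution. It preserves the product of the Bernoulli law with parameter $r$ and the uniform law.

The noise provides two independent uniform variables $L_e$ and $U_e$ for each edge. For a box $\la$ and $\xi\in\{0,1\}$, the \emph{sweep} $S^\xi_\la$ visits the edges of $\la$ in increasing order of $L_e$. At $e$ it applies $J_r$ to $(\omega_e,U_e)$, where $r\in\{p',p\}$ is the $\phi^\xi_\la$-probability that $e$ is open given the current state of the other edges. Call this value $r^\xi_\la(e)$. The sweep preserves the product of $\phi^\xi_\la$ with the law of the noise. Its inverse is the sweep in decreasing order.

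The values $r^\xi_\la(e)$ are increasing functions of the initial configuration. If all sweeps start from the same configuration, induction along the order of the edges shows that, for $e$ in $\la\subseteq\la'$,
\begin{equation}\label{sandwich}
r^0_\la(e)\leq r^0_{\la'}(e)\leq r^1_{\la'}(e)\leq r^1_\la(e).
\end{equation}
If $S^\xi_\la$ starts from a sample of $\phi^\xi_\la$, the mean of $r^\xi_\la(e)$ is $\phi^\xi_\la(\omega_e)$. Starting instead from $\omega$, stochastic domination gives
\begin{equation}\label{disagree}
(p-p')\,\pee\big(r^0_\la(e)\neq r^1_\la(e)\big)\leq\phi^1_\la(\omega_e)-\phi^0_\la(\omega_e)\longrightarrow0
\end{equation}
as $\la\uparrow\Z^d$. So almost surely all the values in \eqref{sandwich} equal one number $r(e)$ when $\la$ is large. Let $S$ apply $J_{r(e)}$ at every edge $e$. It commutes with shifts, and it is finitary because an agreement in one box fixes $r(e)$.

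The map $S$ preserves the law. Indeed, given finitely many edges, take a box $\Delta$ such that $r^0_\Delta=r^1_\Delta$ on these edges with probability close to one. This event depends only on the data in $\Delta$. On it, the outputs of $S$, of $S^1_\Delta$ and of every $S^1_\la$ with $\la\supseteq\Delta$ coincide on the given edges. It remains to use that $S^1_\la$ preserves the product of $\phi^1_\la$ with the noise, and that $\phi^1_\la\to\phi$ on $\Delta$.

Define $\tilde S$ in the same way from the sweeps in decreasing order. Fix an edge $e$. Almost surely there is a box $\Delta$ in which the two decreasing sweeps, started from the output of $S$, use the same value at $e$. For large $\la$ the outputs of $S^1_\la$ and $S$ coincide on $\Delta$. By \eqref{sandwich}, $\tilde SS$ then agrees at $e$ with $(S^1_\la)^{-1}S^1_\la$, which is the identity. Likewise $S\tilde S$ is the identity.

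Let $T$ be the composition of $k$ sweeps $S$ with independent noises. In a box $\la$, its output lies between two configurations which depend only on the noise. These are the results of $k$ free sweeps started with all edges closed, and of $k$ wired sweeps started with all edges open. Both are finite Markov chains with positive transition probabilities, so their laws converge to $\phi^0_\la$ and $\phi^1_\la$. Their probability of disagreeing at $e$ therefore tends to $\phi^1_\la(\omega_e)-\phi^0_\la(\omega_e)$ as $k\to\infty$. Choosing first $\la$ and then $k$ large, we can apply Lemma \ref{cftp} with $E$ constant.
\end{proof}

Call a site $x$ \emph{spare} if the path $x,\ x+e_2,\ x+e_2+e_1,\ x+e_1$ is open and the edge $\{x+e_2,x+2e_2\}$ is closed. This has positive probability. The only edge parallel to $e_1$ in this definition is the one based at $x+e_2$. The edge $\{x+e_2,x+2e_2\}$ prevents $x$ and $x+e_2$ from both being spare, whatever the state of the edges parallel to $e_1$. Hence changing the edges $\{x,x+e_1\}$ at spare sites does not change the set of spare sites.

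Let $E$ be $\omega$ with all these edges closed, and let $b$ record their true states. The ends of each such edge are connected without using any of them. So, given $E$, they are open independently with probability $p$. Thus $\omega\cong(E,b)$ is a non-trivial independent extension of the non-constant field $E$. By Lemmas \ref{adjoin} and \ref{fk}, $E$ is stable. Theorem \ref{direct} applies, with $Z$ a noise. \qed

\subsection{Proof of Theorem \ref{contours}}

By \eqref{BR} it suffices to prove the statement for the Potts model. Couple $\si$ with $\omega$ as in Section \ref{setup}. The pair $(G,\omega)$ is an independent extension of $G$, so $(G,\omega)\to G$ splits. As in \cite{RS}, we now use the fact that \emph{relative} colors of clusters can be handled without knowing which cluster is infinite.

\begin{lemma}\label{colors}
The map $(G,\omega)\to\omega$ splits.
\end{lemma}

\begin{proof}
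Extract from the noise an i.i.d.\ field $c$ of uniform colors and an independent field of fair bits. Apply Lemma \ref{tower} to the bits, with a cube of side $L$. For each cube $D$ of the tower, let $\partial D$ be its inner vertex boundary. Let $z(D)$ be the vertex of $\partial D$ whose cluster is largest, ties being broken lexicographically.

This vertex is a finitary function of $\omega$. Indeed, a sufficiently large window displays all finite clusters which meet $\partial D$. Since there is at most one infinite cluster, it also shows that the remaining vertices of $\partial D$, if any, lie in one cluster which is larger than all of these.

For each cluster $K\subseteq D\setminus\partial D$, with lexicographically first vertex $y$, exchange the relative color $\si_K-\si_{z(D)}$ with the symbol $c_y$. No vertex $z(D)$ is recolored. Given $\omega$, the tower and the colors of all other clusters, these relative colors are independent and uniform. So the exchange is a law-preserving involution. It involves only differences of colors, and hence defines a finitary isomorphism $T$ of $(\omega,G,N)$ which fixes $\omega$.

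Suppose that $\la_1$ lies in a cube $D$ of the tower, and that all finite clusters meeting $\la_1$ lie in $D\setminus\partial D$. The probability of this tends to one as $L\to\infty$ and $\eta\to0$. A vertex of $\la_1$ then either belongs to a recolored cluster, or is joined to $z(D)$ by a finite open path. Its new color relative to $z(D)$ is a symbol $c_y$ in the first case, and $0$ in the second. So on this event the new value of $G_0$ is determined by finitely many coordinates of $(\omega,N)$. Lemma \ref{cftp} applies with $E=\omega$.
\end{proof}

By Lemmas \ref{fk} and \ref{colors}, the field $(G,\omega)$ is stable, and hence so is $G$. It remains to exhibit $G$ as a non-trivial independent extension. For this we use a pattern without self-overlaps.

Call $x$ \emph{spare} if, for some color $s$, the configuration equals $s$ on $(x+\la_2)\setminus\{x\}$ and $s+1$ on $x+(\la_3\setminus\la_2)$. This event has positive probability and is a local function of $G$.

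Two distinct spare sites are at supremum distance more than $3$. To see this, suppose that $0$ and $y\in\la_3\setminus\{0\}$ are both spare. By symmetry we may assume that $y_1>0$. Choose $z$ with $z_1=y_1-3$, with $|z_j|\leq2$ and $|z_j-y_j|\leq2$ for $j\geq2$, and with $z_2\neq0$. The pattern at $0$ forces $\si_z=\si_{z+e_1}$, and the pattern at $y$ forbids it.

Consequently, recoloring the spare sites leaves them spare. It also creates no new spare site: a site within distance $3$ of an old one is excluded, and the window of any other site is unchanged.

Let $E$ be the contour field of the configuration in which each spare site is given the color $s$ of its neighbors. Let $b_x=\si_x-s$ at the spare sites, and $b_x=0$ elsewhere. Then $G\cong(E,b)$ by local maps, and $E$ is not constant. By the Gibbs property, given $E$, the $b_x$ at the spare sites are independent, with weight $e^{4d\beta}$ on $0$ and weight $1$ on each other color. So the extension is non-trivial, and $E$ is stable by Lemma \ref{adjoin}. Theorem \ref{direct} completes the proof. \qed

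\end{document}
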